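\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{H\hspace{-3pt}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathsf K}
\newcommand{\D}{\mathsf D}
\newcommand{\Bl}{\mathsf B}
\newcommand{\B}{\mathrm B}
\newcommand{\bb}{\mathsf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\Sa}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ot}{\tilde{\mathcal O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
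\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\title{Sampling from a log-concave distribution with compact support\\ in $d^{2/3+o(1)}$ oracle calls per sample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cost per sample of drawing many points from a log-concave distribution on a convex body $\K\subset\R^d$, given a separation oracle for $\K$ and a first-order oracle for the potential. Suppose that $\K$ lies between concentric balls of radii $r$ and $R$, that the potential oscillates by $O(d)$, and put $\Gamma=dR/r$. Starting from scratch, $N$ nearly independent samples can be generated with $\Gamma\sqrt N+N\min(\Gamma^{2/3},d)^{1+o(1)}$ calls, up to logarithmic factors, and the second term is necessary. For bounded $R/r$, the optimal amortized cost is thus $d^{2/3+o(1)}$, which is sublinear in the dimension. The proof rests on a new geometric inequality: for an isotropic log-concave measure, the part of the boundary whose normals are close to a given $k$-dimensional subspace has weighted area at most $k\,d^{o(1)}$.
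\end{abstract}

\section{Introduction}

Posterior distributions of constrained parameters are often log-concave and supported on a convex body $\K\subset\R^d$. To estimate their moments or quantiles one needs many samples. The relevant measure of complexity is then the number of times, per sample, that the algorithm must consult the potential and the constraint.

Brosse, Durmus, Moulines and Pereyra \cite{BDMP} studied how this number grows with $d$ when $\K$ lies between two balls of fixed radii. They obtained the bound $\Ot(d^5)$ for a proximal Langevin algorithm. The exponent has since been lowered several times, but the best guarantees still require of order $d^2$ membership tests, or $d$ boundary normals, for every sample, even after the body has been rounded. We show that in this setting the optimal exponent for separation oracles is $2/3$. More generally, we find the amortized complexity as a function of both the dimension and the ratio of the radii, up to a factor $d^{o(1)}$.

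Section~\ref{sec:algo} describes the algorithm, states the upper and lower bounds, and relates them to earlier work. The geometric inequality behind the exponent $2/3$ is the subject of Section~\ref{sec:area}. Section~\ref{sec:conv} analyses the Markov chain, and Section~\ref{sec:lower} constructs the hard instances. All proofs are collected in Section~\ref{sec:proofs}.

\section{An adaptive billiard sampler}\label{sec:algo}

\subsection{Presentation of the algorithm}

Let $d\ge2$, let $\K\subset\R^d$ be a convex body, and let $\pi$ have density proportional to $e^{-f}\one_\K$. We write $|\cdot|$ for the Euclidean norm, $\B(x,r)$ for closed balls and $\gamma$ for the standard Gaussian measure. The letters $c,C$ denote positive universal constants.

\begin{assumption}\label{H1}
$\B(0,r)\subset\K\subset\B(0,R)$ for known $0<r\le R$.
\end{assumption}

\begin{assumption}\label{H2}
$f:\R^d\to\R$ is convex, and $\max_{\B(0,r)}f-\min_\K f\le\Delta$ for a known $\Delta\ge0$.
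\end{assumption}

No smoothness is assumed. We normalize $f(0)=0$, so that $f\ge-\Delta$ on $\K$ and $f\le\Delta$ on $\B(0,r)$. We set
\[
m=d+\Delta,\qquad \Gamma=mR/r .
\]
An \emph{oracle call} at $x$ returns $f(x)$ and a subgradient of $f$, and tells whether $x\in\K$. If $x\notin\K$, it also returns a unit vector $u$ with $\ip{u}{y-x}\le0$ for all $y\in\K$. The answer is a fixed measurable function of $x$. One Euclidean projection onto $\K$ supplies such a vector. Arithmetic is exact.

We call $(X_1,\dots,X_N)$ an \emph{$\varepsilon$-sample} of $\pi$ if
\begin{equation}\label{eq:sample}
\Big|\E\prod_{i=1}^N\varphi_i(X_i)-\prod_{i=1}^N\pi(\varphi_i)\Big|\le\varepsilon
\qquad\text{for all measurable }\varphi_i:\R^d\to[-1,1].
\end{equation}
In particular, each $X_i$ is within $\varepsilon$ of $\pi$ in total variation.

\paragraph{The lifted measure.}
Fix $\beta\ge0$ and an accuracy $\eta\in(0,1/2)$. Let $V_\beta(x)=f(x)+\beta|x|^2$ and $\pi_\beta\propto e^{-V_\beta}\one_\K$, so that $\pi_0=\pi$. In dimension $n=d+1$, define
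\begin{equation}\label{eq:lift}
\D=\{(x,t):x\in\K,\ V_\beta(x)\le t\le H\},\qquad
\mu\propto e^{-t}\one_\D,\qquad H=8m+2\log(1/\eta).
\end{equation}
The body $\D$ contains $\B(0,r_\beta)\times[2m,4m]$, where $r_\beta=\min(r,\sqrt{m/\beta})$. One oracle call gives a separation oracle for $\D$.

\paragraph{The transition kernel.}
Let $A$ be a positive definite $d\times d$ matrix, and let $\bar A=\diag(A,n)$. Change coordinates by $z\mapsto\bar A^{-1/2}(z-(0,3m))$, keeping the names $\D$ and $\mu$. The density of $\mu$ is now proportional to $e^{-\ip{\cc}{z}}\one_\D$, where $\cc=\sqrt n\,e_n$. From the known parameters one computes $\bb\ge n$ such that
\[
\B(0,1/\bb)\subset\D\subset\B(0,\bb).
\]
Take the step size $h=(\eta/\bb)^{C}$, with $C$ large, and consider the free flight
\[
\Psi_s(z,v)=(z+sv-s^2\cc/2,\ v-s\cc).
\]
A state $(z,v)\in\D\times\R^n$ is \emph{blocked} if the position of $\Psi_s(z,v)$ is outside $\D$ for some $s\in[0,h]$. Let $\Bl$ be the set of blocked states. Let $\hat\nu(z)$ be the unit separating vector returned at $(1+h^{3/4})z$, or $e_1$ if that point belongs to $\D$. With $\mathsf R_zv=v-2\ip{v}{\hat\nu(z)}\hat\nu(z)$, define
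\[
\Phi(z,v)=
\begin{cases}
\Psi_h(z,v)&\text{if }(z,v)\notin\Bl,\\
(z,\mathsf R_zv)&\text{if }(z,v)\in\Bl\text{ and }(z,-\mathsf R_zv)\in\Bl,\\
(z,-v)&\text{otherwise.}
\end{cases}
\]
The kernel $P$ on $\D$ draws $v\sim\gamma$ and an independent integer $\mathsf T\ge0$ with $\PP(\mathsf T=j)=h(1+h)^{-j-1}$. It then moves $z$ to the position of $\Phi^{\mathsf T}(z,v)$. Free flights are skipped by bisection, so the cost depends on $h$ only through $\log(1/h)$.

The kernel $Q_{\beta,A}$ on $\K$ lifts $x$ to $(x,t)$, where $t-V_\beta(x)$ is a standard exponential variable. If $t>H$, it returns $x$. Otherwise it applies $P$ a total of $\lceil C\log n\log(1/\eta)\rceil$ times, undoes the change of coordinates, and returns the first component.

\paragraph{The sampler.}
A \emph{cooling run} produces one point of law close to $\pi$, by decreasing $\beta$ from a large value to $0$ (Section~\ref{sec:cool}). Let $j_*=\lceil\log_2N\rceil$, $\lambda_j=2^{-j}R^2$ and $A_0=2R^2I$.
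\begin{enumerate}[nosep]
\item For $j=0,\dots,j_*-1$, perform a new cooling run, followed by $2M_j$ steps $X_1,\dots,X_{2M_j}$ of $Q_{0,A_j}$. Here $M_j$ is $2^j$ times a logarithmic factor. Set
\[
A_{j+1}=\frac1{M_j}\sum_{i=1}^{M_j}(X_{2i}-X_{2i-1})(X_{2i}-X_{2i-1})^\top+2\lambda_{j+1}I .
\]
\item Perform a new cooling run and output the next $N$ steps of $Q_{0,A_{j_*}}$.
\end{enumerate}
The remaining parameters, and a cap on the total number of calls, are fixed in Section~\ref{sec:pfupper}.

\subsection{Context and contributions}

For $n\ge3$, write $\Lambda_n=\exp(C\sqrt{\log n\,\log\log n})=n^{o(1)}$, with $C$ large enough. In the statement below, $\Ot$ hides a fixed power of $\log(N\Gamma/\varepsilon)$.

\begin{theorem}\label{thm:upper}
Assume {\bf H\ref{H1}} and {\bf H\ref{H2}}. For all $N\ge1$ and $\varepsilon\in(0,1/2)$, the sampler outputs an $\varepsilon$-sample of $\pi$ of size $N$, with an expected number of oracle calls
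\[
\Ot\Big(\Gamma\sqrt N+N\,\Lambda_{d+1}\min(\Gamma^{2/3},d)\Big).
\]
If only values of $f$ and membership in $\K$ are available, the same holds with this bound multiplied by $d$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There are universal constants $c,\varepsilon_0>0$ such that the following holds. Let $f=0$, $\Delta=0$ and $R\ge2r$, and suppose that $\log^3(Nd)\le c\min(\Gamma^{2/3},d)$. Consider a randomized algorithm which outputs an $\varepsilon_0$-sample of size $N$ for every $\K$ satisfying {\bf H\ref{H1}} and every separation oracle. On some such input, its expected number of calls is at least
\[
c\,N\min(\Gamma^{2/3},d)\big/\log^3(Nd).
\]
\end{theorem}

Suppose that $R/r\ge2$ is fixed and $\Delta=O(d)$. The average cost of the first $N$ samples is then $d/\sqrt N+d^{2/3+o(1)}$, up to logarithms, with all preprocessing included. It is sublinear as soon as $N$ is a positive power of $d$. It is optimal when $N\ge d^{2/3}$ and $N$ is polynomial in $d$. For general radii, the amortized cost is sublinear up to the threshold $R/r=d^{1/2-o(1)}$, and essentially linear beyond it.

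Among Langevin methods, the projected algorithm of \cite{BEL} needs $\Ot(d^7)$ iterations for the uniform law, and the proximal algorithm of \cite{BDMP} needs $\Ot(d^5)$; see also \cite{Leh}. These bounds are polynomial in $1/\varepsilon$. With a membership oracle, geometric random walks cost $\Ot(d^2)$ calls per sample once the body is in near-isotropic position \cite{JLLV,KVZ}. For $R/r$ of order $d$, one sample requires nearly $d^2$ such calls \cite{Vem}. For bounded $R/r$, Theorem~\ref{thm:upper} gives the amortized membership cost $d^{5/3+o(1)}$.

The closest work is that of Liu, Peng, Stepin and Tang \cite{LPST}. They simulate reflected kinetic dynamics, in the body or in the epigraph of the potential, and use the accelerated relaxation proved by Eberle and L\"orler \cite{EL}. From a warm start they obtain $\Ot(d^2\|\Cov\pi\|^{1/2}/r)$ membership calls. The cost of such dynamics is governed by the number of reflections, hence by a ratio of surface area to volume. In isotropic position the classical bound on this ratio is $d$, and the cube shows that its order cannot be improved in general.

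Our algorithm follows this approach, and its ingredients are known. Billiard samplers appear in \cite{GP,PP}, and discrete reflection with a reversibility check in \cite{Nea}. Gaussian cooling is from \cite{CV}, and covariance estimation from growing batches is from \cite{JLLV,LPST}. The test function in our mixing proof follows \cite{CLW,EL}. The new points are the bound on the area in isotropic position (Theorem~\ref{thm:area}), which brings the cost below $d$, and the matching lower bound. Our hard instances use random polytopes, as does Nazarov's proof \cite{Naz} that Ball's bound \cite{Bal} on Gaussian perimeter is sharp.

Three limitations should be noted. Our bound for a single sample is $\Ot(\Gamma)$, and we do not know whether the term $\Gamma\sqrt N$ is necessary. Theorem~\ref{thm:upper} applies to projection oracles, but Theorem~\ref{thm:lower} does not, since a projection may reveal many facets at once. Finally, independence is meant in the sense of \eqref{eq:sample}, which is weaker than closeness to $\pi^{\otimes N}$ in total variation.

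\section{Boundary area in isotropic position}\label{sec:area}

Let $\D\subset\R^n$, $n\ge3$, be any convex body. Let $\mu$ be a probability measure with density $e^{-W}\one_\D$, where $W$ is convex and continuous on $\D$. Denote by $\sigma$ the surface measure on $\partial\D$ weighted by $e^{-W}$, and by $\nu$ the outer unit normal, which exists $\sigma$-almost everywhere. For a positive semidefinite matrix $A$, put
\[
\Sa(A)=\int_{\partial\D}|A^{1/2}\nu|\,\dd\sigma .
\]
Up to a constant, this is the rate at which a particle of law $\mu$, with Gaussian velocity of covariance $A$, hits the boundary. The functional $\Sa$ is monotone, subadditive and homogeneous of degree $1/2$. It is unchanged when $\mu$ is pushed forward by $z\mapsto Tz+z_0$ and $A$ is replaced by $TAT^\top$. Thus $\Sa(\Cov\mu)$ is the total weighted area in isotropic position.

\begin{theorem}\label{thm:area}
Suppose that $\mu$ is centered with identity covariance. For every subspace $F$ of dimension $k\ge1$,
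\[
\sigma\big\{w\in\partial\D:\ |P_{F^\perp}\nu(w)|\le1/\Lambda_n\big\}\le\Lambda_n\,k,
\]
where $P_{F^\perp}$ is the orthogonal projection onto $F^\perp$.
\end{theorem}

The proof is given in Section~\ref{sec:pfarea}. The cube shows that the factor $k$ is needed. The difficulty is that the sections of $\D$ parallel to $F$ can be very thin although $\mu$ is isotropic, so the $k$-dimensional area bound cannot be applied section by section. We average the sections by optimal transport. We then show that a typical averaged point is far from all supporting hyperplanes whose normals are close to $F$. Moving halfway to this point costs only $O(k)$ in relative entropy, and this bounds the area.

\begin{corollary}\label{cor:area}
If $\Cov\mu\preceq A+B$, where $A,B\succeq0$ and $B$ has rank at most $k\in\{1,\dots,n\}$, then
\[
\Sa(\Cov\mu)\le\Lambda_n\big(k+\Sa(A)\big).
\]
In particular, if a convex body is at Banach--Mazur distance $\mathsf d$ from the Euclidean ball and its uniform law is isotropic, then its ratio of surface area to volume is at most $C\Lambda_n(n\mathsf d)^{2/3}$.
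\end{corollary}

We now return to the measure \eqref{eq:lift}, in the coordinates $(x,t)$.

\begin{lemma}\label{lem:lift}
Assume {\bf H\ref{H1}} and {\bf H\ref{H2}}, and let $\beta\ge0$.
\begin{enumerate}[label=\alph*),nosep]
\item If $X\sim\pi_\beta$ and $t-V_\beta(X)$ is an independent standard exponential variable, then $\PP(t>H)\le\eta/100$ and $\beta\,\E|X|^2\le2m$.
\item If $A\succeq\Cov\pi_\beta$, then $\Cov\mu\preceq4\bar A$.
\item $\Sa(\diag(I,0))\le5m/r_\beta$ and $\Sa(\diag(0,1))\le3$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:rate}
Assume {\bf H\ref{H1}} and {\bf H\ref{H2}}. Let $\beta=0$ and $\Sigma=\Cov\pi$. If $A\preceq3(\Sigma+\lambda I)$, then
\[
\Sa(\bar A)\le C\Lambda_{d+1}\min(\Gamma^{2/3},d)+C\sqrt\lambda\,m/r .
\]
\end{proposition}

These three statements are proved in Section~\ref{sec:pfrate}. The exponent $2/3$ arises as follows. Since $\tr\Sigma\le R^2$, all but $k$ eigenvalues of $\Sigma$ are at most $R^2/k$. The small ones contribute $\Gamma/\sqrt k$ to the collision rate. By Corollary~\ref{cor:area}, the large ones add only $k$, up to the factor $\Lambda_n$.

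\section{Convergence analysis}\label{sec:conv}

\subsection{One transition}

\begin{proposition}\label{prop:kernel}
Assume {\bf H\ref{H1}} and {\bf H\ref{H2}}. The kernel $Q=Q_{\beta,A}$ leaves $\pi_\beta$ invariant. Started from $\pi_\beta$, it makes at most $C(1+\Sa(\bar A))\log^3(\bb/\eta)$ calls in expectation. If $A\succeq\Cov\pi_\beta$, then
\[
\|Q\varphi-\pi_\beta(\varphi)\|_{L^1(\pi_\beta)}\le\eta\qquad\text{whenever }|\varphi|\le1 .
\]
With values and membership only, the same holds for a modified field $\hat\nu$, at $Cd$ times the cost.
\end{proposition}

The proof is given in Section~\ref{sec:pfkernel}. It treats the discrete map $\Phi$ directly, and requires neither a smooth boundary nor exact normals.

\subsection{The cooling run}\label{sec:cool}

Let $q=\lceil\log(1/\eta)\rceil+3$ and $\rho_\beta=\min(R,\sqrt{2m/\beta})$. Define
\[
\beta_0=0,\qquad\beta_1=R^{-2},\qquad
\beta_{j+1}=\beta_j+\frac{\sqrt{\beta_j}}{\rho_{\beta_j}\sqrt q}\quad(j\ge1),
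\]
and stop at the first index $J$ with $\beta_J\ge Cm^2(d+q)/r^2$. A cooling run draws a point from $\mathcal N(0,I/(2\beta_J))$, and replaces it by $0$ if it lies outside $\K$. For $j=J,\dots,0$, it then applies one step of $Q_{\beta_j,A}$ with $A=\min(\beta_j^{-1},R^2)I$.

\begin{proposition}\label{prop:cool}
Assume {\bf H\ref{H1}} and {\bf H\ref{H2}}, and let $B_0=C\Gamma\log^C(\Gamma/\eta)$. A cooling run can be coupled with $X\sim\pi$ so that its output equals $X$ on an event $\mathcal E$ with
\[
\PP(\mathcal E^c)\le B_0\eta,\qquad \E[\one_{\mathcal E}\cdot\textup{number of calls}]\le B_0 .
\]
\end{proposition}

The proof is given in Section~\ref{sec:pfcool}. Propositions~\ref{prop:rate}, \ref{prop:kernel} and~\ref{prop:cool} are combined in Section~\ref{sec:pfupper} to give Theorem~\ref{thm:upper}.

\section{Hard instances}\label{sec:lower}

We place a random polytope of dimension
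\[
k=\big\lfloor\min\big(d/2,(\Gamma/4)^{2/3}\big)\big\rfloor
\]
inside a body of aspect ratio $R/r$. It has about $Nk$ facets, and we show that any sampler must see all of them, up to logarithmic factors.

By scaling, assume that $r=1/\sqrt2$ and $R\ge\sqrt2$. Let $p=1/(N+100)$. Let $\tau\ge2$ be such that a standard normal variable exceeds $\tau+1/\tau$ in absolute value with probability $p$. Then $\tau^2$ is of order $\log(1/p)$. For a small constant $c_0$, draw $M=\lfloor c_0k/(p\tau^4)\rfloor$ independent standard Gaussian vectors $g_i\in\R^k$, and define
\begin{align*}
\|x\|_*&=\max\Big(|x|,\ \max_{i\le M}|\ip{g_i}{x}|/\tau\Big),\\
\K&=\big\{(x,y)\in\R^k\times\R^{d-k}:\ \|x\|_*/\sqrt k+|y|\le1,\ |x|\le R/\sqrt2\big\}.
\end{align*}
Let $\mathcal G$ be the event that $|g_i|\le\sqrt k(1+\tau^{-2})$ for all $i$. On $\mathcal G$ we have $\|x\|_*\le\sqrt k|x|$, so $\K$ satisfies {\bf H\ref{H1}}. For a unit vector $\theta\in\R^k$, let
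\[
\mathsf C(\theta)=\{g\in\R^k:\ |\ip{g}{\theta}|>\tau+1/\tau\},\qquad\text{so that }\gamma(\mathsf C(\theta))=p .
\]

\begin{lemma}\label{lem:hard}
There is a universal $c_1>0$ such that the following holds under the hypotheses of Theorem~\ref{thm:lower}. Fix $(g_i)\in\mathcal G$. Let $(x_j,y_j)_{j\le N}$ be an $\varepsilon_0$-sample of the uniform law on $\K$, and let $\mathsf U=\bigcup_{j:x_j\neq0}\mathsf C(x_j/|x_j|)$. With probability at least $3c_1/2$, the set $\mathsf U$ contains no $g_i$ and satisfies $\gamma(\mathsf U)\ge c_1$.
\end{lemma}

Lemma~\ref{lem:hard} and Theorem~\ref{thm:lower} are proved in Section~\ref{sec:pflower}.

\section{Proofs}\label{sec:proofs}

A measure is \emph{$t$-strongly log-concave} if its density multiplied by $e^{t|z|^2/2}$ is log-concave. We use the following published results, in dimension at most $n$.
\begin{enumerate}[label=(F\arabic*),nosep]
\item\label{F:caf} The Brenier map from $\gamma$ to a $t$-strongly log-concave measure is the gradient of a convex function and is $t^{-1/2}$-Lipschitz \cite{Caf}. Under such a measure, a centered $1$-Lipschitz function $w$ satisfies $\E e^{sw}\le e^{s^2/(2t)}$.
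\item\label{F:gauge} If $X$ is isotropic and log-concave, $G\sim\gamma$, and $\mathsf N\ge0$ is convex and positively homogeneous, then $\E\,\mathsf N(G)\le C\log n\;\E\,\mathsf N(X)$ \cite[Theorem~1.5]{BK}.
\item\label{F:loc} For $n$ large, a compactly supported isotropic log-concave measure $\mu$ on $\R^n$ can be written as $\mu=\E\mu_T$. Here $\mu_T$ has density proportional to $e^{\ip{\theta}{z}-T|z|^2/2}$ with respect to $\mu$, the vector $\theta$ is random, and $c/\log^2n\le T\le1$. With probability at least $1/2$, $\Cov\mu_T\succeq I/2$. This is stochastic localization \cite{Eld}; see \cite[Proposition~2.3]{BK}.
\item\label{F:poin} A log-concave measure $\mu$ has Poincar\'e constant at most $C\log n\,\|\Cov\mu\|$ \cite{Kla}. The logarithm of its density has variance at most $n$ \cite{FMW}.
\end{enumerate}
We also use two classical facts on a centered log-concave real variable of variance $s^2$ \cite{LV}: its density is at most $1/s$, and it is nonnegative with probability at least $1/e$.

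\subsection{Proof of Theorem~\ref{thm:area}}\label{sec:pfarea}

Replacing $\mu$ by its product with the uniform law on an isotropic cube of fixed dimension, we may assume that $n$ is large. Write $z=(x,y)\in F\times F^\perp$. Let $L=C\log^2n$ with $C$ large, and set
\begin{gather*}
\ell=\Big\lceil\sqrt{\log n/\log L}\Big\rceil,\qquad
\alpha_j=(16L)^{-j-1},\qquad
\mathsf q=\big(n\log(3/\alpha_\ell)\big)^{1/\ell},\\
J_j=2\mathsf q^j,\qquad
\epsilon=\frac{\alpha_\ell}{\sqrt{32\,\mathsf q(\ell+1)}} .
\end{gather*}
Then $\log(1/\alpha_\ell)\le\log(1/\epsilon)\le C\sqrt{\log n\log\log n}$. Let $h_\D$ be the support function of $\D$, and $\mathbb S$ the unit sphere of $F$. For nonempty $\mathcal C\subset\mathbb S$, define
\[
g_{\mathcal C}(x,y)=\sup\big\{\ip ax+\ip by-h_\D(a,b):\ a\in\mathcal C,\ |b|\le\epsilon\big\},\qquad g=g_{\mathbb S}.
\]
These functions are convex, nonpositive on $\D$, and $\epsilon$-Lipschitz in $y$.

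\begin{lemma}\label{lem:deep}
Let $\mu'$ be a measure on $\D$ of the form considered in Section~\ref{sec:area}. Suppose that it is centered and $1$-strongly log-concave, with $\Cov\mu'\succeq\kappa I$ and $\kappa=c/\log^2n$. Then $\mu'(g\le-\alpha_\ell)\ge4^{-k-1}$.
\end{lemma}

\begin{proof}
\emph{Step 1: few directions have a short tail.} For $0\le j<\ell$, let
\[
\mathbb S_j=\big\{a\in\mathbb S:\ \mu'\big(\ip ax\ge\alpha_j\sqrt{J_j}\big)\le e^{-J_j}\big\},
\]
and let $\mathbb S_\ell=\mathbb S$. We have $\alpha_0\sqrt2\le\sqrt\kappa/10$. So for every $a$, the probability defining $\mathbb S_0$ is at least $1/e-1/10>e^{-2}$, and $\mathbb S_0$ is empty.

We claim that $\mathbb S_j$ is covered by at most $e^{J_j}$ balls of radius $L\alpha_j$. For $j=\ell$ this follows from the volumetric bound $(3/\alpha_\ell)^k$. For $j<\ell$, put $J=J_j\ge2$ and $u=\alpha_j\sqrt J$. Suppose that $\mathbb S_j$ contains $M=\lceil e^J\rceil$ points $a_i$ at mutual distances larger than $L\alpha_j$. The tail function of $\ip{a_i}x$ is log-concave, at least $1/e$ at $0$, and at most $e^{-J}$ at $u$. It is therefore at most $e^{-sJ+s-1}$ at $su$, for $s\ge1$. Hence
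\[
\E_{\mu'}\max_i\ip{a_i}x_+\le u+\frac{Mue^{-J}}{J-1}\le3u .
\]
By \ref{F:gauge} and Sudakov's Gaussian minoration, the left side is at least $c\sqrt\kappa\,Lu/\log n$. This contradicts the choice of $L$, and the claim follows.

Every $a\in\mathbb S$ belongs to $\mathbb S_j\setminus\mathbb S_{j-1}$ for some $1\le j\le\ell$. Partition this set into at most $e^{J_j}$ \emph{cells of level $j$}, each of diameter at most $2L\alpha_j=\alpha_{j-1}/8$.

\medskip
\emph{Step 2: the mean on one cell.} Let $\mathcal C$ be a cell of level $j$, and pick $a_0\in\mathcal C$. Write $\alpha=\alpha_{j-1}$ and $J=J_{j-1}$. The function $w=g_{\mathcal C}-\ip{a_0}{x}$ is $(\alpha/4)$-Lipschitz. By \ref{F:caf},
\[
\mu'\big(w<\E_{\mu'}w-\alpha\sqrt J/2\big)\le e^{-2J}.
\]
Since $a_0\notin\mathbb S_{j-1}$, the set $\{\ip{a_0}x\ge\alpha\sqrt J\}$ has measure larger than $e^{-J}$. So at some point of $\D$ we have $0\ge g_{\mathcal C}\ge\alpha\sqrt J+\E_{\mu'}w-\alpha\sqrt J/2$. As $\mu'$ is centered, this gives
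\begin{equation}\label{eq:cell}
\E_{\mu'}g_{\mathcal C}\le-m_j,\qquad m_j=\tfrac12\alpha_{j-1}\sqrt{J_{j-1}} .
\end{equation}

\emph{Step 3: averaging the sections.} The conditional law of $y$ given $x$ is $1$-strongly log-concave. Let $T_x$ be the Brenier map from the standard Gaussian measure of $F^\perp$ to this law. Take $x$ with its marginal law under $\mu'$, and an independent standard Gaussian vector $G$. Define
\[
X=(x,T_x(G)),\qquad \bar T=\E_xT_x,\qquad \bar X=\E[X\mid G]=(0,\bar T(G)).
\]
Then $X\sim\mu'$, $\bar X\in\D$, and $\bar T$ is $1$-Lipschitz by \ref{F:caf}. For a cell of level $j$, Jensen's inequality and \eqref{eq:cell} give $\E g_{\mathcal C}(\bar X)\le-m_j$. The first component of $\bar X$ is constant, so $g_{\mathcal C}(\bar X)$ is an $\epsilon$-Lipschitz function of $G$. Therefore
\[
\PP\big(g_{\mathcal C}(\bar X)>-m_j/2\big)\le e^{-m_j^2/(8\epsilon^2)}\le e^{-(\ell+1)J_j}.
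\]
The sum of these probabilities over all cells is at most $\ell e^{-2\ell}\le1/2$. Also $m_j/2\ge2\alpha_\ell$ for all $j$. Thus $g(\bar X)\le-2\alpha_\ell$ with probability at least $1/2$. By convexity, $Z=(X+\bar X)/2$ satisfies
\begin{equation}\label{eq:Zdeep}
\PP\big(g(Z)\le-\alpha_\ell\big)\ge1/2 .
\end{equation}

\emph{Step 4: the entropy cost.} This step is in the spirit of the transport proofs of the Brunn--Minkowski inequality \cite{Kno,McC}. Let $\Ent$ denote differential entropy. The maps $T_x$ and $(T_x+\bar T)/2$ are Lipschitz gradients of convex functions, with derivatives that are nonsingular almost everywhere. The change of variables formula gives
\begin{align*}
\Ent(X)&=\Ent(x)+\Ent(G)+\E\log\det\nabla T_x(G),\\
\Ent(Z)&=\Ent(x)-k\log2+\Ent(G)+\E\log\det\tfrac12\big(\nabla T_x(G)+\nabla\bar T(G)\big).
\end{align*}
Since $\nabla\bar T=\E_x\nabla T_x$ and $\log\det$ is concave, $\Ent(Z)\ge\Ent(X)-k\log2$. If $e^{-W'}$ is the density of $\mu'$, convexity gives $\E W'(Z)\le\E W'(X)=\Ent(X)$. Hence $\KL(Z\,\|\,\mu')\le k\log2$. For any Borel set $\mathsf A$,
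\[
\PP(Z\in\mathsf A)\log\frac1{\mu'(\mathsf A)}\le\KL(Z\,\|\,\mu')+\log2 .
\]
The lemma now follows from \eqref{eq:Zdeep}.
\end{proof}

Decompose $\mu=\E\mu_T$ as in \ref{F:loc}. When $\Cov\mu_T\succeq I/2$, center $\mu_T$ and dilate it by $\sqrt T$. Lemma~\ref{lem:deep} applies to the resulting measure and its support. This change of variables multiplies $g$ by $\sqrt T\le1$. Hence
\begin{equation}\label{eq:deep}
\mu(g\le-\alpha_\ell)\ge\tfrac12\,4^{-k-1}.
\end{equation}

Let $\mathsf V=\{w\in\partial\D:|P_{F^\perp}\nu|\le\epsilon/2\}$. For $w\in\mathsf V$ we have $|P_F\nu|\ge1/2$, so $\nu/|P_F\nu|$ is admissible in the definition of $g$. This gives $g((1-u)w)\ge-2u\ip w\nu$ for $u\in[0,1]$. In the coordinates $z=(1-u)w$, the volume element is $(1-u)^{n-1}\ip w\nu\,\dd u$ times the surface element. Thus
\[
\mu(g>-s)\ge s\,\sigma(\mathsf V)/2+o(s)\qquad(s\to0^+).
\]
The function $s\mapsto\mu(g\le-s)$ is log-concave by Pr\'ekopa's theorem, and equals $1$ at $0$. It is therefore at most $e^{-s\sigma(\mathsf V)/2}$ for all $s\ge0$. Comparing with \eqref{eq:deep} gives $\sigma(\mathsf V)\le Ck/\alpha_\ell$, which proves the theorem.\qed

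\subsection{Proofs of Corollary~\ref{cor:area}, Lemma~\ref{lem:lift} and Proposition~\ref{prop:rate}}\label{sec:pfrate}

\begin{proof}[Proof of Corollary~\ref{cor:area}]
By affine invariance, assume that $\mu$ is isotropic. Then $A$ has at most $k$ eigenvalues smaller than $1$, so $P_{F^\perp}\preceq A$ for some $F$ of dimension $k$. Theorem~\ref{thm:area} and Markov's inequality give
\[
\sigma(\partial\D)\le\Lambda_nk+\Lambda_n\int|P_{F^\perp}\nu|\,\dd\sigma\le\Lambda_n(k+\Sa(A)).
\]
For the second assertion, place the body between $\B(0,1)$ and $\B(0,\mathsf d)$. Then $\Sa(I)\le n$ by the divergence theorem, and $\tr\Cov\mu\le\mathsf d^2$. Take $k=\lceil(n\mathsf d)^{2/3}\rceil$ and $A=(\mathsf d^2/k)I$ if this $k$ is at most $n$. Otherwise take $k=n$ and $A=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
a) The pair $(X,t)$ has density proportional to $e^{-t}$ on the epigraph of $V_\beta$ over $\K$. Let $(x^*,t^*)$ be a lowest point of this epigraph, so that $t^*\le0$. The contraction of ratio $1/2$ about this point maps the epigraph into itself. Hence $\E e^{(t-t^*)/2}\le2^n$. It follows that $\PP(t>H)\le2^ne^{-H/2}\le\eta/100$ and $\E t\le2n\log2$. Finally, $\beta\,\E|X|^2\le\E t-1+\Delta\le2m$.

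b) By a), the $x$-marginal of $\mu$ is at most $2\pi_\beta$, so its covariance is at most $2A$. By \ref{F:poin}, $\Var_\mu t\le n$. A positive semidefinite matrix with two diagonal blocks is at most twice its block diagonal part.

c) Let $z_0=(0,3m)$ and $\nu=(\nu_x,\nu_t)$. The divergence theorem and $t\ge-\Delta$ give
\[
\int\ip{w-z_0}{\nu}\,\dd\sigma=n-\E_\mu(t-3m)\le5m,\qquad\int\nu_t\,\dd\sigma=-1 .
\]
The first integrand is at least $r_\beta|\nu_x|$ everywhere, which proves the first bound. It is at least $5m$ on the face $\{t=H\}$, so this face has $\sigma$-measure at most $1$. Elsewhere $\nu_t\le0$. Hence $\int|\nu_t|\,\dd\sigma\le3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
Let $s_1^2\ge\dots\ge s_d^2$ be the eigenvalues of $\Sigma$, and let $s_{d+1}=0$. For $1\le k\le n$, Lemma~\ref{lem:lift}\,b) gives $\Cov\mu\preceq4s_k^2\diag(I,0)+B$, with $B\succeq0$ of rank at most $k$. By Corollary~\ref{cor:area} and Lemma~\ref{lem:lift}\,c),
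\[
\Sa(\Cov\mu)\le\Lambda_n(k+10s_km/r).
\]
Since $s_k\le R/\sqrt k$, the choice $k=\min(\lceil\Gamma^{2/3}\rceil,n)$ bounds the right side by $C\Lambda_n\min(\Gamma^{2/3},d)$.

Let $\Sigma'$ be the covariance of $x$ under $\mu$. A linear form of variance $s^2$ under $\pi$ has density at most $2/s$ under $\mu$, hence variance at least $s^2/48$. Thus $\Sigma\preceq48\Sigma'$. Moreover, $\diag(\Sigma',0)\preceq2\Cov\mu+2\diag(0,n)$. Therefore
\[
\bar A\preceq C\big(\Cov\mu+\lambda\diag(I,0)+\diag(0,n)\big).
\]
We conclude by subadditivity, Lemma~\ref{lem:lift}\,c), and $\sqrt n\le C\min(\Gamma^{2/3},d)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:kernel}}\label{sec:pfkernel}

We work in the coordinates used to define $\Phi$, where $\sigma(\partial\D)=\Sa(\bar A)$. Unmarked norms and inner products of functions are those of $L^2(\mu\otimes\gamma)$. The symbol $O^*(h^a)$ stands for a quantity bounded in absolute value by $\bb^C\log^C(1/h)\,h^a$. Here $C$ does not depend on the exponent chosen in the definition of $h$. The divergence theorem gives $\sigma(\partial\D)\le\bb(n+|\cc|\bb)=O^*(1)$.

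\paragraph{Invariance and cost.}
The flow $\Psi_s$ preserves Lebesgue measure and the energy $\ip\cc z+|v|^2/2$. Let $\mathsf F(z,v)=(z,-v)$. On $\Bl^c$, the map $\mathsf F\Phi=\mathsf F\Psi_h$ is a measure-preserving involution of $\Bl^c$. On $\Bl$, it applies the orthogonal involution $v\mapsto-\mathsf R_zv$ when the image is in $\Bl$, and the identity otherwise. So $\Phi$ is a bijection preserving $\mu\otimes\gamma$. Consequently $P$ preserves $\mu$, and $Q$ preserves $\pi_\beta$.

Every blocked state has the form $\Psi_{-s}(w,v)$, with $w\in\partial\D$ and $s\in[0,h]$. This parametrization has Jacobian $|\ip v{\nu(w)}|$. By the area formula,
\begin{equation}\label{eq:flux}
p_0:=(\mu\otimes\gamma)(\Bl)\le h\,\sigma(\partial\D).
\end{equation}
Along a free flight, $x$ is affine and $t$ is concave in time. The times at which $x\in\K$ and $t\ge V_\beta(x)$ therefore form an interval, while the first time at which $t$ exceeds $H$ is explicit. So the next blocked step is found by bisection with $O(\log(\mathsf T+2))$ calls, and it is executed with $O(1)$ calls. In stationarity, the expected cost of $P$ is at most
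\[
C\,\E\big[(1+p_0\mathsf T)\log(\mathsf T+2)\big]\le C\big(1+\sigma(\partial\D)\big)\log(1/h).
\]
This gives the stated cost of $Q$.

\paragraph{Discrete reflections are nearly exact.}

\begin{lemma}\label{lem:refl}
Let $u\in H^1(\mu;\R^n)$ satisfy $\ip u\nu=0$ on $\partial\D$, and let $\psi(z,v)=\ip v{u(z)}$. Then
\[
\int_\Bl|\psi\circ\Phi-\psi|\,\dd(\mu\otimes\gamma)=O^*(h^{17/16})\,\|u\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Velocities with $|v|>\sqrt n+5\sqrt{\log(1/h)}$ contribute $O^*(h^5)\|u\|$, so we may assume that $|v|=O^*(1)$. Write $z=(1-s)w$ with $w\in\partial\D$. For $s\le\bb^{-2}$, the measures $\mu(\dd z)$ and $\dd s\,\sigma(\dd w)$ are comparable up to factors $O^*(1)$. The gauge $\|\cdot\|_\D$ is $\bb$-Lipschitz, so a blocked state has $s\le s_0=O^*(h)$. Integration along rays gives, for $0\le s\le s_0$,
\begin{equation}\label{eq:trace}
\begin{aligned}
\int|u((1-s)w)|^2\,\dd\sigma&=O^*(1)\|u\|_{H^1}^2,\\
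\int|u((1-s)w)-u(w)|^2\,\dd\sigma&=O^*(h)\|u\|_{H^1}^2 .
\end{aligned}
\end{equation}

Let $\mathsf p=\nu/\ip w\nu$ be the gradient of the gauge at $w$. With $\delta=h^{5/8}$, put
\[
\omega(w)=\sup_{|y|\le\delta}\big\{\|w+y\|_\D-1-\ip{\mathsf p}y\big\}.
\]
We claim that $\int\omega\,\dd\sigma=O^*(\delta^2)$. Let $\delta'=\sqrt n\,\delta$ and
\[
\omega_i(z)=\|z+\delta'e_i\|_\D+\|z-\delta'e_i\|_\D-2\|z\|_\D .
\]
By convexity, $\omega(w)\le\sum_i\omega_i(w)$. By convexity and homogeneity, $(1-s)\omega_i(w)\le\omega_i((1-s)w)$. It therefore suffices to bound $\int\omega_i\,\dd\mu$. On a line parallel to $e_i$, the integral of $\omega_i$ is at most $2\bb\delta'^2$. The density of $\mu$ on a chord is largest at an endpoint. Hence $\int\omega_i\,\dd\mu\le2\bb\delta'^2\sigma(\partial\D)$, and the claim follows.

Call $w$ \emph{flat} if $\omega(w)\le h^{9/8}$. The other boundary points have $\sigma$-measure $O^*(h^{1/8})$. Let $w$ be flat and $s\le s_0$. The point $(1+h^{3/4})z$ is outside $\D$ and within $O^*(h^{3/4})$ of $w$. For every unit vector $e\perp\nu$, the point $(w+\delta e)/(1+h^{9/8})$ is in $\D$. The separation property gives $\delta\ip{\hat\nu(z)}e\le O^*(h^{3/4})$. Thus
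\begin{equation}\label{eq:normal}
\hat\nu(z)=\pm\nu(w)+O^*(h^{1/8}).
\end{equation}
Suppose in addition that $(z,v)$ falls in the third case of the definition of $\Phi$. Since $(z,v)$ is blocked and $w$ is flat,
\[
s\le h\ip{\mathsf p}v_++O^*(h^{9/8}).
\]
Since $(z,-\mathsf R_zv)$ is not blocked and $\ip{\mathsf p}{\cdot}\le1$ on $\D$, \eqref{eq:normal} gives $s\ge h\ip{\mathsf p}v-O^*(h^{9/8})$. So, for given $w$ and $v$, the depth $s\ge0$ is confined to an interval of length $O^*(h^{9/8})$.

It follows that the blocked states for which $w$ is not flat, or the third case occurs, have measure $O^*(h^{9/8})$. On them we use $|\psi\circ\Phi-\psi|\le2|v||u(z)|$. By Cauchy--Schwarz and \eqref{eq:trace}, they contribute $O^*(h^{9/16}h^{1/2})\|u\|_{H^1}$. On the remaining blocked states, \eqref{eq:normal} and $\ip{u(w)}{\nu}=0$ give
\[
|\psi\circ\Phi-\psi|\le2|v|\,|\ip{\hat\nu(z)}{u(z)}|\le O^*(1)\big(|u(z)-u(w)|+h^{1/8}|u(w)|\big).
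\]
By \eqref{eq:trace}, they contribute $O^*(h^{9/8})\|u\|_{H^1}$.
\end{proof}

The only property of $\hat\nu$ used here is \eqref{eq:normal}. With values and membership only, compute the gauge by bisection to precision $h^2$. Define $\hat\nu(z)$ by normalizing the vector of its difference quotients at $z$ with step $\delta/2$, taking $e_1$ if this vector vanishes. For flat $w$ and $s\le s_0$, these quotients equal the coordinates of $\mathsf p$ up to $O(h^{1/2})$, and $|\mathsf p|\ge1/\bb$. So \eqref{eq:normal} holds again, at a cost of $O(n\log(1/h))$ calls per blocked step.

\paragraph{Mixing.}
Let $\varphi:\D\to[-1,1]$ have mean zero. Let $U$ be the unitary operator of composition with $\Phi$, and put
\[
\bar\varphi=\sum_{j\ge0}h(1+h)^{-j-1}U^j\varphi,\qquad \mathsf e=\|\varphi-\bar\varphi\| .
\]
Then $|\bar\varphi|\le1$, $P\varphi=\int\bar\varphi\,\dd\gamma$, and
\begin{equation}\label{eq:res}
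(I-U)\bar\varphi=h(\varphi-\bar\varphi).
\end{equation}
Since $U$ is unitary, \eqref{eq:res} implies $\ip{\bar\varphi}{\varphi-\bar\varphi}\ge0$. Therefore
\begin{equation}\label{eq:dec}
\|P\varphi\|^2\le\|\varphi\|^2-\mathsf e^2,\qquad\|(U-I)\varphi\|\le3\mathsf e .
\end{equation}
We need a lower bound on $\mathsf e$.

There is a field $u\in H^1(\mu;\R^n)$ such that
\[
\operatorname{div}u-\ip\cc u=-\varphi,\quad \ip u\nu=0\text{ on }\partial\D,\quad
\|u\|^2\le C\log n\,\|\varphi\|^2,\quad\|\nabla u\|\le\|\varphi\|,
\]
where $\nabla u$ is measured in Hilbert--Schmidt norm. For smooth data, take the gradient of the solution of the Neumann problem. The first inequality then follows from \ref{F:poin} and Lemma~\ref{lem:lift}\,b). The second follows from Reilly's formula, because the domain and the potential are convex \cite{KM}. In general, approximate $\varphi$ in $L^2$, and $\D$ from outside by smooth convex bodies. Then pass to a weak $H^1$ limit in the identity $\int\ip u{\nabla\chi}\dd\mu=\int\varphi\chi\,\dd\mu$, $\chi\in C^\infty(\R^n)$, which encodes both the equation and the boundary condition.

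Let $\psi=\ip vu$, and let $\xi=\ip v{(\nabla u)v}-\ip\cc u$ be its derivative along the free flight. Then $\int\xi\,\dd\gamma=-\varphi$ and $\|\xi\|^2\le3\|\varphi\|^2$. We have
\[
h^{-1}(U-I)\psi=\zeta+\zeta',\qquad
\zeta=\one_{\Bl^c}\,\frac1h\int_0^h\xi\circ\Psi_s\,\dd s,\qquad
\zeta'=\one_\Bl\,\frac{U\psi-\psi}h .
\]
Here $\|\zeta\|\le\|\xi\|$, and $\|\zeta'\|_{L^1}=O^*(h^{1/16})\|\varphi\|$ by Lemma~\ref{lem:refl}. By \eqref{eq:res}, $|\ip{\bar\varphi}{\zeta+\zeta'}|\le\mathsf e\|\psi\|$. Hence
\begin{equation}\label{eq:one}
|\ip\varphi\zeta|\le\mathsf e\big(\|\xi\|+\|\psi\|\big)+O^*(h^{1/16})\|\varphi\| .
\end{equation}

It remains to compare $\ip\varphi\zeta$ with $\ip\varphi\xi=-\|\varphi\|^2$. Extend $\varphi$ by zero outside $\D$, and let $\tilde\varphi$ be its product with the square root of the density of $\mu$. With $\gamma_{s^2}$ the Gaussian density of covariance $s^2I$, a direct computation gives
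\[
\mathsf c(s):=\ip{\varphi}{\varphi\circ\Psi_s}=e^{-s^2|\cc|^2/8}\int_{\R^n}\tilde\varphi\,(\gamma_{s^2}*\tilde\varphi)\,\dd z .
\]
By Plancherel's theorem, $\mathsf c$ is nonincreasing. Also $\mathsf c(h)\ge\ip\varphi{U\varphi}-2p_0$. So, for $s\le h$, \eqref{eq:dec} gives
\[
\|\one_{\Bl^c}(\varphi\circ\Psi_s-\varphi)\|^2\le2\|\varphi\|^2-2\mathsf c(s)\le9\mathsf e^2+4p_0 .
\]
The set $\Psi_s(\Bl^c)$ has measure $1-p_0$. Thus the integral of $(\varphi\xi)\circ\Psi_s$ over $\Bl^c$ is within $\sqrt{p_0}\,\|\xi\|$ of $-\|\varphi\|^2$. Averaging over $s$, we obtain
\[
\|\varphi\|^2\le|\ip\varphi\zeta|+3(\mathsf e+\sqrt{p_0})\|\xi\| .
\]
Together with \eqref{eq:flux} and \eqref{eq:one}, this yields $\|\varphi\|\le C\sqrt{\log n}\;\mathsf e+O^*(h^{1/16})$. By \eqref{eq:dec},
\[
\|P\varphi\|^2\le\Big(1-\frac c{\log n}\Big)\|\varphi\|^2+O^*(h^{1/8}).
\]
The function $P\varphi$ is again centered and bounded by $1$, so this inequality can be iterated. After $\lceil C\log n\log(1/\eta)\rceil$ steps, every function bounded by $1$ is within $\eta/2$ of its mean in $L^2(\mu)$. By Lemma~\ref{lem:lift}\,a), the truncation at $H$ adds at most $4\eta/100$ to the error.\qed

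\subsection{Proof of Proposition~\ref{prop:cool}}\label{sec:pfcool}

We first show that each transition has a warm ideal input. The ideal input at level $j<J$ has law $\pi_{\beta_{j+1}}$, and at level $J$ it is the initial Gaussian. We claim that this law is at most $e^3\pi_{\beta_j}$ outside a set to which it gives mass at most $\eta$.

For $j=0$, the density ratio is at most $e$. For $1\le j<J$, write $\beta=\beta_j$, $\delta=\beta_{j+1}-\beta_j\le\beta$, and $\bar\rho=\E_{\pi_\beta}|x|$. By Lemma~\ref{lem:lift}\,a), $\bar\rho\le\rho_\beta$. The measure $\pi_\beta$ is $2\beta$-strongly log-concave, so $\Var|x|\le1/(2\beta)$. By Jensen's inequality,
\[
w:=\frac{\dd\pi_{\beta+\delta}}{\dd\pi_\beta}\le e^{\delta(\E|x|^2-|x|^2)}
\le\exp\Big(\frac\delta{2\beta}+2\delta\bar\rho\,(\bar\rho-|x|)\Big).
\]
By \ref{F:caf}, $\E_{\pi_\beta}w^q\le\exp(q/2+q^2\delta^2\bar\rho^2/\beta)\le e^{2q}$. Hence $\pi_{\beta+\delta}(w>e^3)\le e^{3-q}\le\eta$.

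For $j=J$, the density ratio on $\K$ is $e^{f(x)}\,\E[(e^{-f}\one_\K)(Y)]$, where $Y$ is the initial Gaussian. The subgradients of $f$ at $0$ have norm at most $\Delta/r$, so the expectation is at most $e$. Also $f\le1$ on $\B(0,r/m)$, and $Y$ lies in this ball with probability at least $1-\eta$. This proves the claim.

By Proposition~\ref{prop:kernel}, the transition at level $j$ maps its ideal input to a law within $C\eta$ of $\pi_{\beta_j}$. Couple this output with the next ideal input, and the last output with $X\sim\pi$. Let $\mathcal E$ be the event that all couplings succeed and that no input falls in its exceptional set. Then $\PP(\mathcal E^c)\le C(J+1)\eta$. The expected cost of each transition on $\mathcal E$ is at most $e^3$ times its stationary cost.

Throughout the run, $\bb$ is polynomial in $\Gamma$ and $q$. For $\beta\ge R^{-2}$, Lemma~\ref{lem:lift}\,c) gives
\[
\Sa(\bar A)\le C\Big(\frac m{r\sqrt\beta}+\sqrt m\Big).
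\]
The interval $[\beta,2\beta]$ contains at most $C\sqrt q\min(R\sqrt\beta,\sqrt m)$ levels. The product of these two bounds is at most $C\sqrt q\,\Gamma$. There are $O(\log(\Gamma q))$ such intervals, and the level $\beta=0$ has $\Sa(\bar A)\le C\Gamma$. This bounds both $J$ and the cost.\qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:pfupper}

Take $\mathsf l=\lceil C\log(N\Gamma/\varepsilon)\rceil$, $M_j=\lceil C2^j\mathsf l^2\rceil$ and $\eta=e^{-C\mathsf l^2}$, with the constants chosen large in this order. All logarithms in Propositions~\ref{prop:kernel} and~\ref{prop:cool} are then bounded by powers of $\mathsf l$. By Proposition~\ref{prop:cool}, we can couple the algorithm with an ideal one, in which every stage starts from a point of law $\pi$ independent of the past.

Call $A_j$ \emph{good} if
\[
\Sigma+\lambda_jI\preceq A_j\preceq3(\Sigma+\lambda_jI).
\]
The matrix $A_0$ is good. Condition on a good $A_j$. The ideal chain of stage $j$ is stationary. Applying Proposition~\ref{prop:kernel} successively to the last factor in \eqref{eq:sample}, we see that its first $M$ states form an $M\eta$-sample, for every $M$.

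We next show that $A_{j+1}$ is good with high probability. Let $S=\Sigma+\lambda_{j+1}I$ and
\[
Y_i=S^{-1/2}(X_{2i}-X_{2i-1})/\sqrt2,\qquad
\Xi=\frac1{M_j}\sum_{i=1}^{M_j}Y_iY_i^\top-S^{-1/2}\Sigma S^{-1/2}.
\]
Then $|Y_i|^2\le2^{j+2}\le4N$, and $A_{j+1}=2S^{1/2}(I+\Xi)S^{1/2}$ is good if $\|\Xi\|\le1/2$. If the $X_i$ were independent, the matrix Bernstein inequality \cite{Tro} would give
\[
\PP(\|\Xi\|>1/4)\le2d\exp(-cM_j2^{-j}).
\]
Since $\|\Xi\|\le4N$, this would imply $\E\tr\Xi^{2\mathsf l}\le2d\,16^{-\mathsf l}$. Now $\tr\Xi^{2\mathsf l}$ is a linear combination of products of the type in \eqref{eq:sample}, with coefficients of total absolute value at most $(CdN)^{2\mathsf l}$. By the choice of $\eta$, the ideal chain satisfies $\E\tr\Xi^{2\mathsf l}\le3d\,16^{-\mathsf l}$. Hence $A_{j+1}$ fails to be good with probability at most $3d\,4^{-\mathsf l}$.

Let $\mathcal E$ be the event that all the $A_j$ are good and that the events of Proposition~\ref{prop:cool} hold for all cooling runs. Then $\PP(\mathcal E^c)\le\varepsilon/8$. By Propositions~\ref{prop:rate} and~\ref{prop:kernel}, a stationary step with a good $A_j$ costs
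\[
\Ot\big(\Lambda_{d+1}\min(\Gamma^{2/3},d)+2^{-j/2}\Gamma\big).
\]
There are $\Ot(2^j)$ such steps for each $j\le j_*$, and $2^{j_*}<2N$. Adding the cooling runs, the expected cost on $\mathcal E$ is at most a known number
\[
B=\Ot\big(\Gamma\sqrt N+N\Lambda_{d+1}\min(\Gamma^{2/3},d)\big).
\]

Finally, stop the algorithm after $8B/\varepsilon$ calls, and output zeros in that case. Its expected cost is then at most $2B$. Its output differs from the ideal one with probability at most $\varepsilon/4$. The error in \eqref{eq:sample} is thus at most $N\eta+\varepsilon/4+\varepsilon/2\le\varepsilon$. The version with values and membership follows from the last assertion of Proposition~\ref{prop:kernel}.\qed

\subsection{Proofs of Lemma~\ref{lem:hard} and Theorem~\ref{thm:lower}}\label{sec:pflower}

By taking $c$ small in Theorem~\ref{thm:lower}, we may assume that $k/\tau^4\ge C\log(Nd)$, with $C$ as large as needed.

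\begin{proof}[Proof of Lemma~\ref{lem:hard}]
Under the uniform law $\pi$ on $\K$, the direction $\theta=x/|x|$ has a density on the sphere proportional to
\[
\|\theta\|_*^{-k}\;\PP\big(\mathsf Z\le R\|\theta\|_*/\sqrt{2k}\big),\qquad \mathsf Z\sim\mathrm{Beta}(k,d-k+1).
\]
We have $\E\mathsf Z\le k/d$, and $k^{3/2}\le\Gamma/4$ means that $R/\sqrt{2k}\ge2k/d$. So the probability above lies in $[1/2,1]$.

To bound the normalizing constant, let $\xi\sim\mathcal N(0,I/k)$. Suppose that $|\xi|\ge1-\tau^{-2}$ and that $|\ip{g_i}\xi|\le\tau(1-\tau^{-2})$ for all $i$. Then $\xi/|\xi|$ has $\|\cdot\|_*$-norm $1$. The first condition fails with probability at most $e^{-k/\tau^4}$. On $\mathcal G$, each of the other conditions holds with probability at least $\gamma([-\tau+2/\tau,\tau-2/\tau])\ge e^{-Cp}$. By \v Sid\'ak's inequality \cite{Sid}, they hold together with probability at least $e^{-CpM}$. This is at least $e^{-k/(8\tau^4)}$ if $c_0$ is small. Hence the density of $\theta$ with respect to the uniform probability on the sphere is at most
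\begin{equation}\label{eq:dens}
4e^{k/(8\tau^4)}\|\theta\|_*^{-k}.
\end{equation}

If $\mathsf C(\theta)$ contains some $g_i$, then $\|\theta\|_*>1+\tau^{-2}$. By \eqref{eq:dens}, this has $\pi$-probability at most $4e^{-k/(4\tau^2)}\le1/(Nd)$. By \eqref{eq:sample}, the set $\mathsf U$ contains no $g_i$ with probability at least $1-1/d-\varepsilon_0$.

Next, let $\theta,\theta'$ be independent directions drawn from $\pi$. By \eqref{eq:dens},
\[
\PP\big(|\ip\theta{\theta'}|>\tau^{-2}\big)\le8e^{k/(8\tau^4)}e^{-k/(2\tau^4)}\le p .
\]
When $|\ip\theta{\theta'}|\le\tau^{-2}$, Gaussian hypercontractivity gives
\[
\gamma(\mathsf C(\theta)\cap\mathsf C(\theta'))\le p^{2/(1+\tau^{-2})}\le Cp^2 .
\]
So the function $\mathsf a(g)=\pi(g\in\mathsf C(\theta))$ satisfies $\int\mathsf a\,\dd\gamma=p$ and $\int\mathsf a^2\,\dd\gamma\le Cp^2$. By the Paley--Zygmund inequality, $\gamma(\mathsf a\ge p/2)\ge c$. Since $Np\ge1/101$, \eqref{eq:sample} gives
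\[
\E\gamma(\mathsf U)\ge\int\big(1-(1-\mathsf a)^N\big)\dd\gamma-\varepsilon_0\ge4c_1-\varepsilon_0
\]
for a universal $c_1>0$. Thus $\PP(\gamma(\mathsf U)\ge c_1)\ge3c_1-\varepsilon_0$. We take $\varepsilon_0=c_1/2$, and we may assume that $1/d\le c_1/2$. The two events then hold together with probability at least $3c_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
To a query $(x,y)$, attach the label $i\in\{0,\dots,M\}$ of the first term attaining the maximum in $\|x\|_*$, where $0$ stands for $|x|$. Membership in $\K$ and a separating vector can be computed from the query, its label $i$, and $g_i$ if $i\ge1$. We use this oracle.

Suppose that the algorithm makes at most $\bar Q$ calls in expectation on every admissible input. Stop it after $Q=\lfloor2\bar Q/c_1\rfloor$ calls. We have $\PP(\mathcal G)\ge1-Me^{-k/(2\tau^4)}\ge2/3$. By Lemma~\ref{lem:hard} and Markov's inequality, the stopped algorithm outputs, with probability at least $c_1/2$, points for which $\mathsf U$ contains no $g_i$ and $\gamma(\mathsf U)\ge c_1$. Fix its internal randomness so that this remains true.

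For each of the $(M+1)^Q$ sequences of labels, simulate the algorithm as if these were the labels of its queries. The resulting set $\mathsf U$ depends on at most $Q$ specified vectors $g_i$, and is independent of the others. So the probability that it has measure at least $c_1$ and avoids all the $g_i$ is at most $e^{-c_1(M-Q)}$. The actual run is one of these simulations. Therefore
\[
c_1/2\le(M+1)^Q\,e^{-c_1(M-Q)} .
\]
Since $M$ is large, this gives $Q\ge cM/\log M\ge cNk/\log^3(Nd)$, and the theorem follows.
\end{proof}

\begin{thebibliography}{BDMP17}\small
\bibitem[Bal93]{Bal} K. Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.} 10, 1993.
\bibitem[BDMP17]{BDMP} N. Brosse, A. Durmus, \'E. Moulines and M. Pereyra. Sampling from a log-concave distribution with compact support with proximal Langevin Monte Carlo. \emph{COLT}, 2017. arXiv:1705.08964.
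\bibitem[BEL18]{BEL} S. Bubeck, R. Eldan and J. Lehec. Sampling from a log-concave distribution with projected Langevin Monte Carlo. \emph{Discrete Comput. Geom.} 59, 2018.
\bibitem[BK25]{BK} P. Bizeul and B. Klartag. Distances between non-symmetric convex bodies: optimal bounds up to polylog. arXiv:2510.20511.
\bibitem[Caf00]{Caf} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.
\bibitem[CLW23]{CLW} Y. Cao, J. Lu and L. Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.} 247, 2023.
\bibitem[CV18]{CV} B. Cousins and S. Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. \emph{SIAM J. Comput.} 47, 2018.
\bibitem[EL24]{EL} A. Eberle and F. L\"orler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. arXiv:2412.16710.
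\bibitem[Eld13]{Eld} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem[FMW16]{FMW} M. Fradelizi, M. Madiman and L. Wang. Optimal concentration of information content for log-concave densities. \emph{High Dimensional Probability VII}, 2016.
\bibitem[GP14]{GP} E. Gryazina and B. Polyak. Random sampling: billiard walk algorithm. \emph{European J. Oper. Res.} 238, 2014.
\bibitem[JLLV21]{JLLV} H. Jia, A. Laddha, Y. T. Lee and S. Vempala. Reducing isotropy and volume to KLS. \emph{STOC}, 2021.
\bibitem[Kla23]{Kla} B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inven. Anal.}, 2023.
\bibitem[KM17]{KM} A. Kolesnikov and E. Milman. Brascamp--Lieb-type inequalities on weighted Riemannian manifolds with boundary. \emph{J. Geom. Anal.} 27, 2017.
\bibitem[Kno57]{Kno} H. Knothe. Contributions to the theory of convex bodies. \emph{Michigan Math. J.} 4, 1957.
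\bibitem[KVZ24]{KVZ} Y. Kook, S. Vempala and M. Zhang. In-and-Out: algorithmic diffusion for sampling convex bodies. \emph{NeurIPS}, 2024.
\bibitem[Leh23]{Leh} J. Lehec. The Langevin Monte Carlo algorithm in the non-smooth log-concave case. \emph{Ann. Appl. Probab.} 33, 2023.
\bibitem[LPST26]{LPST} Y. P. Liu, R. Peng, A. Stepin and C. Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
\bibitem[LV07]{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.
\bibitem[McC97]{McC} R. McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128, 1997.
\bibitem[Naz03]{Naz} F. Nazarov. On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807, 2003.
\bibitem[Nea03]{Nea} R. Neal. Slice sampling. \emph{Ann. Statist.} 31, 2003.
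\bibitem[PP14]{PP} A. Pakman and L. Paninski. Exact Hamiltonian Monte Carlo for truncated multivariate Gaussians. \emph{J. Comput. Graph. Statist.} 23, 2014.
\bibitem[Sid67]{Sid} Z. \v Sid\'ak. Rectangular confidence regions for the means of multivariate normal distributions. \emph{J. Amer. Statist. Assoc.} 62, 1967.
\bibitem[Tro12]{Tro} J. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem[Vem26]{Vem} S. Vempala. A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215.
\end{thebibliography}

\end{document}
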